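\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\def\R{\mathbb R}
\def\g{\mathfrak g}
\def\h{\mathfrak h}
\def\ph{\varphi}
\def\p{\partial}
\def\x{\times}
\def\inv{^{-1}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\evol}{evol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\grad}{grad}

\title[Homogeneous spaces of regular Lie groups]
{Finite dimensional homogeneous spaces of regular Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a regular Lie group modelled on a locally convex space. We prove that a closed
subgroup $H$ is a split Lie subgroup as soon as $G/H$ has finite topological dimension.
Hence every continuous transitive action of a connected regular Lie group on a topological
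manifold is smooth, for a unique smooth structure. If $G$ is a Fr\'echet Lie group, then
$G/H$ is either a finite dimensional manifold or contains a Hilbert cube. As an application
we describe the finite dimensional orbits of groups of real analytic diffeomorphisms.
\end{abstract}

\maketitle

\section{Introduction}

This paper settles the transitive case of Hilbert's fifth problem for infinite dimensional
regular Lie groups (see \ref{regular}): must a continuous transitive action on a finite
dimensional space be smooth? We prove the following.
\begin{itemize}
\item Cartan's closed subgroup theorem holds in finite topological codimension. If $H$ is
  closed in a regular Lie group $G$ and $G/H$ has finite topological dimension, then $H$ is
  a regular Lie subgroup and $G\to G/H$ is a smooth principal bundle. For Fr\'echet Lie
  groups it suffices that $G/H$ contains no Hilbert cube; see \ref{cartan}.
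\item A finite dimensional Polish space with a continuous transitive action of a connected
  regular Lie group is a manifold, and exactly one smooth structure makes the action smooth;
  see \ref{hilbert}. In particular, Omori's theorem on transitive actions of Banach Lie
  groups needs no smoothness; see \ref{omori}.
\item Every nontrivial finite dimensional homogeneous space of the group
  $\Diff^\omega(M)_0$ of real analytic diffeomorphisms is a bundle over a configuration
  space of $M$. So this group has no nontrivial continuous action in dimension below
  $\dim M$; see \ref{orbits} and \ref{ghys}.
\end{itemize}
For locally compact groups the problem was solved by Montgomery and Zippin \cite{MZ}; see also
\cite{HK}. Gleason and Palais \cite{GP} showed that a finite dimensional locally arcwise
connected group is a Lie group, which applies to $G/H$ when $H$ is normal.
Cartan's theorem fails in general, already in Hilbert space, and the problem of finding
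criteria for it is discussed in \cite{AN} and \cite{Neeb}. The results on finite codimension in
\cite{Omori}, \cite{Leslie}, and \cite{Eyni} start from a smooth action or from a Lie
subalgebra. The closest predecessor with purely topological hypotheses is the orbit
classification of Chen and Mann \cite{CM} for groups of homeomorphisms and of
$C^r$-diffeomorphisms. Like them, we measure $G/H$ by the cubes which it contains. Their
proof uses subgroups supported in small balls and the simplicity of these subgroups.
Neither is available for a general Lie group, or for $\Diff^\omega(M)$.
The dimension inequality was asked for by Ghys \cite{Ghys} for smooth diffeomorphisms and was
proved in that case by Hurtado \cite{Hurtado}, even for abstract homomorphisms.
Here all actions are assumed to be continuous.

\section{Some facts about regular Lie groups}

We work in the setting of \cite{Milnor}; see \cite{Neeb} for details and \cite{KM} for many
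examples.

\subsection{Smooth mappings}\label{smooth}
All locally convex spaces are Hausdorff and Mackey complete, so that smooth curves have Riemann
integrals. A mapping is \emph{smooth} if it is continuous and all its iterated directional
derivatives exist and are jointly continuous. Thus a Lie group $G$ is a topological group, and
$G/H$ is Hausdorff for each closed subgroup $H$.

Let $F(p,s)$ be smooth near $\R^m\x\{0\}\subset\R^m\x\R$, with values in a locally convex
space. We write $F=O(s^{k+1})$ if $\p_s^iF(p,0)=0$ for $i\le k$. By Taylor's formula this means
$F=s^{k+1}R$ with $R$ smooth.

\subsection{Regular Lie groups}\label{regular}
Let $G$ be a Lie group with Lie algebra $\g$. A smooth curve $g$ in $G$ is determined by one of
its values and its right logarithmic derivative $\delta g=g'.g\inv$. We have
$$\delta(gh)=\delta g+\Ad(g)\delta h,\qquad \delta(g\inv)=-g\inv.g'.$$
The group is \emph{regular} if each $\xi\in C^\infty([0,1],\g)$ equals $\delta g$ for a smooth
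curve with $g(0)=e$, and if
$$\evol:C^\infty([0,1],\g)\to G,\qquad \evol(\xi)=g(1),$$
is smooth. The restriction of $\evol$ to constant curves is the exponential mapping, and
$T_0\exp=\Id$. Banach Lie groups are regular. So are, for a closed manifold, its gauge groups
and its groups of all, of volume preserving, of symplectic, and of contact diffeomorphisms.

From now on $G$ is regular. We fix a chart $\ph:U\to\g$ with $\ph(e)=0$, $T_e\ph=\Id$, and
$\ph(U)$ convex. We also fix a smooth function $\chi:\R\to[0,1]$ which is $0$ near
$(-\infty,0]$ and $1$ near $[1,\infty)$.

\begin{thm}\label{ift}{\rm \cite[Theorem 2.3]{Gloeckner06}}
Let $E$ be a locally convex space, let $B$ be a Banach space, and let $f$ be a smooth mapping
from a neighborhood of $(y_0,v_0)\in E\x B$ to $B$. If $\p_vf(y_0,v_0)$ is invertible, then
$(y,v)\mapsto(y,f(y,v))$ is a diffeomorphism from an open neighborhood of $(y_0,v_0)$ onto an
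open subset of $E\x B$.
\end{thm}

We shall also need a product formula. Convergence of product integrals is part of the
definition of regularity in \cite{OMYK}. Formulas of Trotter type are proved in
\cite{Gloeckner16} and \cite{Hanusch} under hypotheses which make $\evol$ continuous for the
$C^0$-topology. Since we assume only \ref{regular}, we include a proof. It uses the modified
equations of numerical analysis \cite[Chapter IX]{HLW}.

\begin{lem}\label{product}
Let $c:\R^m\x\R\x\R\to G$ be smooth with $c(p,t,0)=e$, and put $X(p,t)=\p_sc(p,t,0)\in\g$.
If $p_j\to p_0$ in $\R^m$ and $N_j\to\infty$ in $\mathbb N$, then
$$
c\big(p_j,\tfrac{N_j-1}{N_j},\tfrac1{N_j}\big)\cdots
c\big(p_j,\tfrac{1}{N_j},\tfrac1{N_j}\big)\,c\big(p_j,0,\tfrac1{N_j}\big)
\longrightarrow \evol\big(X(p_0,\cdot\,)|_{[0,1]}\big).
$$
\end{lem}

\begin{proof}
For a smooth mapping $\xi:\R^m\x\R\x\R\to\g$ put
$$E_\xi(p,t,s)=\evol\big(\tau\mapsto s\,\xi(p,t+s\tau,s)\big).$$
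We first construct $\xi_0,\xi_1,\dots$ with
\begin{equation}
\ph\circ c-\ph\circ E_{\xi_k}=O(s^{k+1}),\qquad \xi_k(p,t,0)=X(p,t)\ \text{ for }k\ge1.
\tag{1}
\end{equation}
Start with $\xi_0=0$. Given $\xi_k$, write the difference in (1) as
$s^{k+1}Z(p,t)+O(s^{k+2})$, and put $\xi_{k+1}=\xi_k+s^kZ$. Thus $\xi_1=X$.
Let $F=\ph\circ\evol$, $a(\tau)=s\,\xi_k(p,t+s\tau,s)$, and $z(\tau)=Z(p,t+s\tau)$. Near $s=0$,
$$
\ph\circ E_{\xi_{k+1}}-\ph\circ E_{\xi_k}=F(a+s^{k+1}z)-F(a)
=s^{k+1}\int_0^1dF(a+\theta s^{k+1}z)\,z\,d\theta .
$$
The integral is smooth in $(p,t,s)$. At $s=0$ we have $a=0$ and $z$ is the constant $Z(p,t)$,
so the integral equals $Z(p,t)$, because $T_0\exp=\Id$. This proves (1) for $k+1$.

Now fix $k\ge1$. By (1), $c$ and $E_{\xi_k}$ have the same $k$-jet in $s$ at $s=0$. Hence
$\ph(E_{\xi_k}\inv\,c)=s^{k+1}R$, with $R$ smooth near $s=0$. Let $p$ range over a compact
neighborhood of $p_0$, let $t,\tau\in[0,1]$, and let $s$ range over a small compact interval
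around $0$. Put
\begin{align*}
\gamma(p,t,s,\tau)&=\evol\big(\sigma\mapsto \tau s\,\xi_k(p,t+s\tau\sigma,s)\big),\\
\rho(p,t,s,\tau)&=\ph\inv\big(\chi(\tau)\,s^{k+1}R(p,t,s)\big).
\end{align*}
The curve $\tau\mapsto\gamma\rho$ runs from $e$ to $c(p,t,s)$. We have
$\delta_\tau\gamma=s\,\xi_k(p,t+s\tau,s)$, and $\delta_\tau\rho$ is $\chi'(\tau)s^{k+1}$ times
a smooth mapping. Therefore
\begin{equation}
\delta_\tau(\gamma\rho)=s\,\xi_k(p,t+s\tau,s)+s^{k+1}b(p,t,s,\tau),
\tag{2}
\end{equation}
where $b$ is smooth and vanishes for $\tau$ near $0$ and near $1$.

For large $j$ write $N=N_j$ and define $\eta_j:[0,1]\to\g$ by
$$
\eta_j(u)=\xi_k\big(p_j,u,\tfrac1N\big)+N^{-k}\,b\big(p_j,\tfrac iN,\tfrac1N,Nu-i\big)
\qquad\text{for }\tfrac iN\le u\le\tfrac{i+1}N .
$$
This curve is smooth, since the second summand vanishes near the points $i/N$. By (2), applied
on each subinterval, $\evol(\eta_j)$ is the product in the statement. The derivative of order
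$\ell$ of the second summand is $N^{\ell-k}\p_\tau^\ell b$, and $\p_\tau^\ell b$ stays in a
compact set. So $\eta_j\to X(p_0,\cdot\,)$ uniformly, together with all derivatives of order
less than $k$.

Finally let $W$ be a neighborhood of $\evol(X(p_0,\cdot\,))$. Then $\evol\inv(W)$ contains a
neighborhood of $X(p_0,\cdot\,)$ whose definition involves only finitely many derivatives.
Choose $k$ larger than their orders. Then the product, which does not depend on $k$, lies in
$W$ for all large $j$.
\end{proof}

\section{Homogeneous spaces}

In this section $H$ is a closed subgroup of $G$ and $q:G\to G/H$ is the projection.

\subsection{The Lie algebra of a closed subgroup}\label{algebra}
Put $\h=\{X\in\g:\exp(\R X)\subset H\}$.
{\it It has the following properties.
\begin{enumerate}
\item Let $c:\R^m\x\R\to G$ be smooth with $c(p,0)=e$. If $p_j\to p_0$, $0<s_j\to0$, and
  $c(p_j,s_j)\in H$ for all $j$, then $\p_sc(p_0,0)\in\h$.
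\item $\h$ is a closed Lie subalgebra of $\g$, invariant under $\Ad(H)$.
\item A smooth curve $g:[0,1]\to G$ with $g(0)=e$ and with $\delta g$ in $\h$ lies in $H$.
\end{enumerate}}

For (1) let $X=\p_sc(p_0,0)$ and $\lambda>0$. Put $N_j=\lfloor\lambda/s_j\rfloor$ and
$\lambda_j=N_js_j$, so that $\lambda_j\to\lambda$. Apply \ref{product} to the mapping
$((p,\lambda),t,s)\mapsto c(p,\lambda s)$ and the parameters $(p_j,\lambda_j)$. It gives
$c(p_j,s_j)^{N_j}\to\exp(\lambda X)$. So $\exp(\pm\lambda X)\in H$.

For (2), it is clear that $\h$ is closed and is invariant under scalars and under $\Ad(H)$. If
$X,Y\in\h$, then (1) for $c(s)=\exp(sX)\exp(sY)$ gives $X+Y\in\h$. Differentiating
$\Ad(\exp tX)Y$ at $t=0$ now gives $[X,Y]\in\h$.

For (3) let $T\in[0,1]$. The curve $t\mapsto g(T\chi(t))$ is defined on $\R$, and its
logarithmic derivative $\xi$ has values in $\h$. By \ref{product} for $c(t,s)=\exp(s\xi(t))$,
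the point $g(T)=\evol(\xi)$ is a limit of elements of $H$.

\subsection{Transversal mappings}\label{transversal}
Let $f$ be a smooth mapping from an open subset of $\R^n$ to $G$. Call $f$ \emph{transversal}
at $x_0$ if the linear mapping
$$\R^n\to\g/\h,\qquad w\mapsto \p_s|_0\,f(x_0)\inv f(x_0+sw)+\h,$$
is injective.
{\it In this case $q\circ f$ is injective near $x_0$.}

To prove this we may assume that $f$ is defined on $\R^n$, after composing it with a mapping
which is the identity near $x_0$. Suppose that $x_j\ne x_j'$ both tend to $x_0$ and that
$f(x_j)H=f(x_j')H$. Write $x_j'=x_j+s_jw_j$ with $s_j>0$ and $|w_j|=1$, and pass to a
subsequence with $w_j\to w_0$. Apply \ref{algebra}(1) to $c((x,w),s)=f(x)\inv f(x+sw)$. It shows
that the unit vector $w_0$ lies in the kernel of the linear mapping above, a contradiction.

\subsection{Cubes}\label{cubes}
We say that a Hausdorff space \emph{contains an $n$-cube}, or a \emph{Hilbert cube}, if there is
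a continuous injection of $[0,1]^n$, or of $[0,1]^{\mathbb N}$, into it. Such an injection is a
closed embedding. So a space of covering dimension $n$ contains no $(n+1)$-cube.

\begin{thm}\label{cartan}
Let $H$ be a closed subgroup of a regular Lie group $G$. Then
$$\dim\g/\h=\sup\{n: G/H\text{ contains an $n$-cube}\}\in\{0,1,\dots,\infty\}.$$
If this number is finite, then $H$ is a split submanifold of $G$ and a regular Lie group with Lie
algebra $\h$. Moreover $G/H$, with the quotient topology, is then a smooth manifold of this
dimension on which $G$ acts smoothly, and $G\to G/H$ is a smooth principal $H$-bundle.

If the number is infinite and $\g$ is a Fr\'echet space, then $G/H$ contains a Hilbert cube.
\end{thm}

Some restriction on $G/H$ is needed. The integer valued functions form a closed, arcwise
connected subgroup of $L^2([0,1])$ with $\h=0$; this example is due to Hofmann, see \cite{Neeb}.
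Compactness of $G/H$ does not suffice, as $\R^{\mathbb N}/\mathbb Z^{\mathbb N}$ shows.

\begin{proof}
Let $V\subset\g$ be a subspace of finite dimension $n$ with $V\cap\h=0$. Then $\exp|_V$ is
transversal at $0$, so $G/H$ contains an $n$-cube by \ref{transversal}. Thus $\dim\g/\h$ is at
most the supremum. Equality follows once we know that $G/H$ is a manifold of dimension
$\dim\g/\h$ whenever this number is finite.

So assume that $\g=V\oplus\h$ with $V$ finite dimensional. As $\h$ is closed, the projection
$P:\g\to V$ is continuous. For $v,w\in V$ put
$$\Lambda(v)w=\p_s|_0\exp(-v)\exp(v+sw).$$
Then $P\Lambda(0)=\Id_V$. Choose an open ball $V_0\subset V$ around $0$ on which $P\Lambda(v)$
is invertible and on which $\sigma=q\circ\exp$ is injective.

We construct an open neighborhood $U_1$ of $e$ and a smooth mapping $\pi:U_1\to V_0$ with
\begin{equation}
gH=\exp(\pi(g))H\qquad\text{for } g\in U_1.
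\tag{1}
\end{equation}
The method is that of the Frobenius theorem in finite codimension; compare \cite{Hiltunen} and
\cite{Eyni}. For $g\in U$ and $t\in[0,1]$ put $g_t=\ph\inv(t\ph(g))$ and
$\zeta(g,t)=\delta_tg_t$. Consider the ordinary differential equation in $V_0$
\begin{equation}
v'=F(g,t,v):=\big(P\Lambda(v)\big)\inv P\Ad(\exp(-v))\,\zeta(g,t),\qquad v(0)=0.
\tag{2}
\end{equation}
Its solutions on $[0,1]$ are the zeros of the smooth mapping
$$
U\x C([0,1],V_0)\to C([0,1],V),\qquad
(g,v)\mapsto\Big(t\mapsto v(t)-\int_0^tF(g,\tau,v(\tau))\,d\tau\Big).
$$
Since $\zeta(e,t)=0$, this mapping sends $(e,v)$ to $v$. By \ref{ift}, equation (2) has a
solution $v_g:[0,1]\to V_0$ which depends smoothly on $g$ in an open neighborhood $U_1$ of $e$.
It is smooth in $t$ by (2). Put $\pi(g)=v_g(1)$. The curve $h(t)=\exp(-v_g(t))\,g_t$ starts at
$e$ and satisfies
$$\delta h=-\Lambda(v_g)v_g'+\Ad(\exp(-v_g))\,\zeta(g,\cdot\,).$$
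By (2) we have $P\,\delta h=0$. So $h(1)\in H$ by \ref{algebra}(3), which is (1).

As $\sigma$ is injective on $V_0$, (1) determines $\pi(g)$. Put
$V_1=V_0\cap\exp\inv(U_1)$. Then
\begin{equation}
H\cap U_1=\pi\inv(0),\qquad \pi(\exp v)=v\quad\text{for }v\in V_1.
\tag{3}
\end{equation}
Apply \ref{ift} to $(y,v)\mapsto\pi(\ph\inv(y+v))$ on $\h\x V$. It shows that
$g\mapsto((\Id-P)\ph(g),\pi(g))$ is a chart of $G$ near $e$, in which $H$ becomes $\h\x0$. By
translation, $H$ is a split submanifold, and so a Lie group with Lie algebra $\h$. By
\ref{algebra}(3) the evolution mapping of $G$ restricts to one for $H$. So $H$ is regular.

Next we build an atlas for $G/H$. For open $O\subset V_1$ we get $\sigma(O)=q(\pi\inv(O))$
from (1) and (3), and this set is open. So the mappings $g\sigma:V_1\to G/H$, for $g\in G$, are
homeomorphisms onto open sets which cover $G/H$. Suppose that $q(g_0)=g\sigma(v_0)$ with
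$v_0\in V_1$, and choose $h\in H$ with $g\inv g_0h=\exp v_0$. Then
\begin{equation}
(g\sigma)\inv\big(q(g')\big)=\pi(g\inv g'h)\qquad\text{for $g'$ near $g_0$,}
\tag{4}
\end{equation}
which is smooth in $g'$. Substituting $g'=g_1\exp v$ in (4) shows that the chart changes are
smooth, and, letting $g_1$ vary, that the action of $G$ is smooth. By (4) again $q$ is smooth.
It has the smooth local sections $g\sigma(v)\mapsto g\exp v$, so it is a principal bundle.

It remains to find a Hilbert cube when $\g$ is Fr\'echet and $\dim\g/\h=\infty$. For
$y\in\ph(U)$ consider the linear automorphism
$$L_y:\g\to\g,\qquad L_yw=\p_s|_0\,\ph\inv(y)\inv\ph\inv(y+sw).$$
We choose $w_1,w_2,\dots\in\g$ recursively, such that for each $n$ the following holds.
\begin{enumerate}
\item[(5)] The set $K_n=\{\sum_{i\le n}x_iw_i:x\in[0,1]^n\}$ lies in $\ph(U)$, the mapping
  $q\circ\ph\inv$ is injective on $K_n$, and $L_yw_1,\dots,L_yw_n$ are linearly independent
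  modulo $\h$ for all $y\in K_n$.
\end{enumerate}
We begin with $K_0=\{0\}$. Suppose that (5) holds for $n$, and let $y\in K_n$. Extend
$w_1,\dots,w_n$ to $2n+1$ vectors whose images under $L_y$ are independent modulo $\h$. By the
Hahn--Banach theorem there is a continuous linear mapping $\ell:\g\to\R^{2n+1}$ which vanishes
on $\h$, such that $\ell L_y$ maps these vectors to a basis. This remains true on an open
neighborhood $O$ of $y$ in the span of $w_1,\dots,w_n$. Finitely many such sets $O$ cover $K_n$.
Let $W$ be the span of all vectors used for them. For each of these sets,
$$\big\{(y,w)\in O\x W:\ \ell L_yw\in\operatorname{span}(\ell L_yw_1,\dots,\ell L_yw_n)\big\}$$
is a smooth vector bundle over $O$ of rank $\dim W-n-1$. Its total space has dimension
$\dim W-1$, so its projection to $W$ has measure zero. Take $w\in W$ outside these finitely many
null sets. Then
$$f(x,\tau)=\ph\inv\Big(\sum_{i\le n}x_iw_i+\tau w\Big)$$
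is transversal at all points of the compact set $[0,1]^n\x\{0\}$, and hence near it. The mapping
$q\circ f$ is injective on this set, and by \ref{transversal} it is injective near each of its
points. Since $G/H$ is Hausdorff, it is injective on a neighborhood of the set. So (5) holds for
$n+1$ with $w_{n+1}=\varepsilon w$, for every sufficiently small $\varepsilon>0$.

We use the freedom in $\varepsilon$ as follows. Let $D_n\subset K_n\x K_n$ be the compact set of
pairs whose coordinates satisfy $|x_i-x_i'|\ge2^{-n}$ for some $i\le n$. It lies in the open set
$\Omega\subset\ph(U)\x\ph(U)$ of pairs with distinct images in $G/H$. Once $w_1,\dots,w_n$ are
chosen, take a closed absolutely convex neighborhood $B_n$ of $0$ with
$$K_n+B_n\subset\ph(U),\qquad D_n+(B_n\x B_n)\subset\Omega.$$
We arrange that the $B_n$ decrease and form a basis of neighborhoods of $0$. Then we take
$w_{n+1}\in2^{-n-1}B_n$. The series $\sum_ix_iw_i$ now converges uniformly for
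$x\in[0,1]^{\mathbb N}$, and $\sum_{i>n}x_iw_i\in B_n$. If $x\ne x'$, then the pair of their
$n$-th partial sums lies in $D_n$ for large $n$, so the pair of their sums lies in $\Omega$.
Thus $x\mapsto q(\ph\inv(\sum_ix_iw_i))$ is continuous and injective.
\end{proof}

\begin{thm}\label{hilbert}
Let a regular Lie group $G$ act continuously on a Hausdorff space $X$. Assume that $X$ contains
no $(n+1)$-cube for some $n$, or that $G$ is a Fr\'echet Lie group and $X$ contains no Hilbert
cube.
\begin{enumerate}
\item Each stabilizer $G_x$ is a regular split Lie subgroup, and the orbit of $x$ is a
  continuous injective image of the finite dimensional manifold $G/G_x$. Under the first
  assumption $\dim G/G_x\le n$.
\item Suppose that $G$ is connected, that the action is transitive, and that $X$ is a second
  countable Baire space. Then $G/G_x\to X$ is a homeomorphism. So $X$ is a manifold, and it
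  has exactly one smooth structure for which $G\x X\to X$ is smooth.
\end{enumerate}
\end{thm}

\begin{proof}
The stabilizer is closed, and $j:G/G_x\to X$, $j(gG_x)=gx$, is continuous and injective. So each
cube in $G/G_x$ gives one in $X$, and (1) follows from \ref{cartan}.

In (2) the mapping $j$ is bijective and $G/G_x$ is a connected manifold. By the
Poincar\'e--Volterra lemma \cite[23.2]{Forster}, a connected manifold which has a continuous
mapping with discrete fibers to a second countable Hausdorff space is second countable. So
$G/G_x$ is a countable union of compact sets $C_i$. Some $j(C_i)$ has nonempty interior, as $X$
is a Baire space. Since $j|_{C_i}$ is an embedding, $j\inv$ is continuous on this interior. By
equivariance it is continuous everywhere.

Now let $X$ carry any smooth structure for which the action is smooth. Then $j$ is smooth, since
$G\to G/G_x$ has smooth local sections. It has constant rank by equivariance, and it is
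injective, so it is an immersion. The dimensions agree, so $j$ is a diffeomorphism.
\end{proof}

\begin{cor}\label{omori}
\begin{enumerate}
\item A second countable topological manifold without smooth structure admits no continuous
  transitive action of a connected regular Lie group.
\item A connected Banach Lie group which acts continuously, effectively, and transitively on a
  compact metrizable space containing no Hilbert cube is finite dimensional.
\item Let $M$ be a closed connected smooth manifold of positive dimension, and let
  $0\le r<\infty$. No continuous action of a connected regular Lie group on $M$ has image
  $\Diff^r(M)_0$. For $r=0$ this is the identity component of the homeomorphism group.
\end{enumerate}
\end{cor}

\begin{proof}
Statement (1) is contained in \ref{hilbert}. Omori \cite{Omori} proved (2) for smooth actions on
compact manifolds, and \ref{hilbert} reduces it to that case.

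An action as in (3) is transitive. By \ref{hilbert} there is a smooth manifold $M'$, with the
same underlying space as $M$, on which every element of $\Diff^r(M)_0$ is smooth. A continuous
action of $\R$ by smooth diffeomorphisms is smooth \cite[5.2]{MZ}. So the flow of each smooth
vector field of $M$ is smooth on $M'$. Composing such flows and applying them to a point gives
local parametrizations of $M$; hence $\Id:M\to M'$ is smooth. It is equivariant for the
transitive group $\Diff^\infty(M)_0$, so it has constant rank and is a diffeomorphism. But then
$\Diff^r(M)_0\subset\Diff^\infty(M)$, which is false.
\end{proof}

\section{Groups of real analytic diffeomorphisms}

In this section $M$ is a closed connected real analytic manifold of dimension $d\ge1$.

\subsection{The group $\Diff^\omega(M)_0$}\label{diffomega}
The real analytic diffeomorphisms of $M$ form a regular Lie group which acts smoothly on $M$; see
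\cite[43.4]{KM}, and \cite{DS} for the setting used here. Let $G$ be its identity component. The
Lie algebra $\g$ consists of the real analytic vector fields, $\Ad$ is the push forward, and
$\delta g_t=(\p_tg_t)\circ g_t\inv$. The bracket is the negative of the usual one. This does not
affect subalgebras, and we compute with the usual bracket.

For a finite set $\Sigma\subset M$ let $G_\Sigma=\{g\in G:g(\Sigma)=\Sigma\}$. Let $G_\Sigma^k$
be the group of end points of those smooth curves $g_t$ in $G$ with $g_0=\Id$ for which each
$g_t$ has the same $k$-jet as $\Id$ at all points of $\Sigma$. We write $\Conf_m(M)$ for the
connected manifold of subsets of $M$ with $m$ elements.

\subsection{The algebra $C^\omega(M)$}\label{functions}
Put $A=C^\omega(M)$. Choose a real analytic embedding $(u_1,\dots,u_N):M\to\R^N$, see
\cite{Grauert}, and give $M$ the induced metric. We use the following facts.
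{\it
\begin{enumerate}
\item $X=\sum_iX(u_i)\grad u_i$ for each $X\in\g$, and $\sum_i(\grad u_i)(u_i)=d$.
\item The ring $A$ is Noetherian.
\item Each maximal ideal of $A$ is of the form $\mathfrak m_x=\{a:a(x)=0\}$.
\item For finite $\Sigma$, the ideal $\prod_{x\in\Sigma}\mathfrak m_x^{k+1}$ consists of all
  functions whose $k$-jet vanishes on $\Sigma$.
\end{enumerate}}
Here (1) holds since the metric is $\sum_idu_i\otimes du_i$, and (2) is a theorem of Frisch
\cite{Frisch}. For (3), an ideal without common zero contains a nowhere vanishing finite sum of
squares, by compactness. For (4), finitely many products of the functions $u_i-u_i(x)$ generate
each stalk of the corresponding coherent ideal sheaf, so by Cartan's Theorem B \cite{Cartan} they
generate its global sections.

\begin{thm}\label{orbits}
Let $H$ be a proper closed subgroup of $G=\Diff^\omega(M)_0$ such that $G/H$ contains no
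$(n+1)$-cube. Then there are a nonempty finite set $\Sigma\subset M$ and an integer $k$ with
$$G_\Sigma^k\subset H\subset G_\Sigma .$$
The mapping $G/H\to\Conf_{|\Sigma|}(M)$, $gH\mapsto g(\Sigma)$, is a smooth fiber bundle. In
particular $d\,|\Sigma|\le\dim G/H\le n$.
\end{thm}

This is the real analytic counterpart of the orbit classification in \cite{CM}. Bracket
identities of the kind used below go back to the work of Grabowski \cite{Grabowski} on Lie
algebras of vector fields.

\begin{proof}
By \ref{cartan} the subalgebra $\h$ has finite codimension. It is proper, since otherwise $H$
would be open in the connected group $G$. Put
$$\h_1=\{X\in\h:[X,\g]\subset\h\},\qquad \h_2=\{X\in\h_1:[X,\g]\subset\h_1\}.$$
These are the kernels of the representations of $\h$ on $\g/\h$ and of $\h_1$ on $\g/\h_1$. So
they are subalgebras of finite codimension. We study the ideal
$$J=\{a\in A:a\g\subset\h\}\ne A.$$

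We claim first that
\begin{equation}
X\in\h_2,\quad f\in A,\quad fX\in\h_2\quad\Longrightarrow\quad X(f)^2\in J.
\tag{1}
\end{equation}
Put $Z=X(f)X$. For each $a\in A$ we have
$$2aZ=[X,faX]-[fX,aX]\in\h_1.$$
Hence for each $Y\in\g$ we have
$$Z(f)\,Y=[Z,fY]-[fZ,Y]-Y(f)Z\in\h .$$
Since $Z(f)=X(f)^2$, this proves (1).

Next we show that each prime ideal $\mathfrak p\supset J$ has finite codimension in $A$. Suppose
that it does not. Then $\mathfrak p$ contains no subspace of finite codimension in $A$. By
\ref{functions}(1) there are $Y\in\g$ and $u\in A$ with $Y(u)\notin\mathfrak p$. The space
$\{a\in A:aY\in\h_2\}$ has finite codimension, so it contains some $a\notin\mathfrak p$. Then
$X=aY$ lies in $\h_2$ and $X(u)\notin\mathfrak p$. For the same reason there is
$f\notin\mathfrak p$ with $fX\in\h_2$ and $ufX\in\h_2$. By (1), both $X(f)$ and $X(uf)$ lie in
$\mathfrak p$. So
$$f\,X(u)=X(uf)-u\,X(f)\in\mathfrak p,$$
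which is impossible, as neither factor is in $\mathfrak p$.

A finite dimensional integral domain is a field. So by \ref{functions}(3) the prime ideals above
$J$ are the ideals $\mathfrak m_x$ with $x$ in the zero set $\Sigma$ of $J$, and
$\Sigma\ne\emptyset$. As $A$ is Noetherian, $J$ contains a finite product of these prime ideals.
Thus $\Sigma$ is finite and $J\supset\prod_{x\in\Sigma}\mathfrak m_x^{k+1}$ for some $k$.

Let $X\in\g$ have vanishing $k$-jet on $\Sigma$. Then $X(u_i)\in J$ by \ref{functions}(4), and so
$X\in\h$ by \ref{functions}(1). This applies to the logarithmic derivative of each curve in the
definition of $G_\Sigma^k$. By \ref{algebra}(3) we get $G_\Sigma^k\subset H$.

For $h\in H$ we have $\Ad(h)\h=\h$ and $\Ad(h)(aY)=(a\circ h\inv)\Ad(h)Y$. So $H$ preserves $J$,
and therefore $\Sigma$. This gives $H\subset G_\Sigma$.

Real analytic vector fields take arbitrary prescribed values on a finite set. So all orbits of
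$G$ in $\Conf_{|\Sigma|}(M)$ are open, the action is transitive, and $g\mapsto g(\Sigma)$ has
smooth local sections. Hence the smooth equivariant mapping $G/H\to\Conf_{|\Sigma|}(M)$ is a
submersion. Acting with these sections on its fiber over $\Sigma$ gives local trivializations.
\end{proof}

\begin{cor}\label{ghys}
Every continuous action of $\Diff^\omega(M)_0$ on a Hausdorff space of covering dimension less
than $\dim M$ is trivial. For a continuous action on a topological manifold of dimension
$\dim M$, each orbit is either a point, or it is open and equivariantly homeomorphic to a
covering space of $M$.
\end{cor}

\begin{proof}
Apply \ref{orbits} to the stabilizer $H$ of a point which is not fixed. In the first case we get
$d\le n<d$, so there is no such point. In the second case we get $|\Sigma|=1$ and
$\dim G/H=d$. So $G/H\to M$ is a fiber bundle with discrete fiber. By invariance of domain the
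orbit mapping is an open embedding of $G/H$.
\end{proof}

\end{document}
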